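\documentclass[12pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\def\E{\mathbb{E}}
\def\KL{\mathrm{KL}}
\def\dist{\mathrm{dist}}
\def\poly{\mathrm{poly}}
\def\one{\mathbf{1}}
\def\eps{\varepsilon}

\begin{document}

\title{Small-Support Approximate Correlated Equilibria\\ Are Hard to Find}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every $n$-player $n$-action game has an $\eps$-correlated equilibrium of support size $O(\log^2 n)$, for every fixed $\eps$. We show that no efficient algorithm can match this bound. For every sufficiently small constant $\eps$, finding an $\eps$-correlated equilibrium of support size $(\log n)^{c/(\eps\log(1/\eps))}$, where $c>0$ is an absolute constant, takes superpolynomially many payoff queries. When payoffs are given by a circuit, the problem is PPAD-hard under reductions that run in time $N^{O(\log\log N)}$. Support size $(\log n)^{O(1/\eps)}$ is attainable in polynomial time, so the exponent is optimal up to a factor of $O(\log(1/\eps))$.

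The lower bound holds even in games that have a pure $\eps$-Nash equilibrium, and even if the output may be a mixture of that many product distributions. Hence it also applies to the number of rounds of every efficient learning dynamics.
\end{abstract}

\section{Introduction}

Correlated equilibrium has two advantages over Nash equilibrium in large games. First, it is tractable: in an $n$-player $m$-action game an approximate correlated equilibrium can be found in time polynomial in $n$ and $m$, given only the ability to evaluate payoffs. Second, it can be simple. Babichenko, Barman, and Peretz~\cite{BBP} proved that there is always an $\eps$-correlated equilibrium supported on
\begin{equation}\label{eq:bbp}
O\left(\frac{\log m\,(\log m+\log n+\log(1/\eps))}{\eps^4}\right)
\end{equation}
action profiles, out of a possible $m^n$.

Can one have both advantages at once? The proof of (\ref{eq:bbp}) samples from an approximate Nash equilibrium, which is hard to compute. The polynomial-time algorithm in~\cite{BBP} guarantees only support size $O((m\log m+\log n)/\eps^2)$, and that paper leaves open whether the detour through Nash equilibrium can be replaced by an efficient procedure. The swap-regret algorithms of Dagan et al.~\cite{DDFG} and of Peng and Rubinstein~\cite{PR} gave a partial answer. They output a mixture of $(\log m/\eps)^{O(1/\eps)}$ product distributions, which can be turned into an equilibrium of comparable support (see Proposition~\ref{prop:upper}). This is polylogarithmic for fixed $\eps$, but the degree of the polylogarithm grows as $\eps$ decreases, whereas in (\ref{eq:bbp}) it is two.

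In this paper we show that the growth is unavoidable. We prove that finding an $\eps$-correlated equilibrium that is a mixture of at most
\[
(\log m)^{c/(\eps\log(1/\eps))}
\]
product distributions is as hard as finding a Brouwer fixed point (Theorem~\ref{thm:main} and Corollary~\ref{cor:main}). In particular, no polynomial-time algorithm guarantees support size $F(\eps)\cdot(\log nm)^{C}$, for any function $F$ and any constant $C$. This is unconditional for algorithms that access the game by payoff queries. For games given by circuits it holds unless PPAD can be solved in time $N^{O(\log\log N)}$. Table~\ref{table} summarizes the resulting picture.

\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|c|c|c|}
\hline
$\eps$-Correlated Equilibrium & Support Size & \\ \hline
Always exists & $O(\log^2 n)$ & \cite{BBP}\\ \hline
Hard to find & $(\log n)^{c/(\eps\log(1/\eps))}$ & Corollary~\ref{cor:main}\\ \hline
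Found in polynomial time & $(\log n)^{O(1/\eps)}$ & \cite{DDFG,PR}, Proposition~\ref{prop:upper}\\ \hline
\end{tabular}
\caption{Games with $n$ players and $n$ actions per player, for a small fixed $\eps$.}
\label{table}
\end{table}

Lower bounds for swap regret against an adversary appear in~\cite{DDFG,PR}. They do not apply to an algorithm that controls all the players. Lower bounds on the support that hold regardless of computation, such as those of~\cite{SJFR}, cannot exceed (\ref{eq:bbp}). Computational lower bounds for mixtures of few product distributions were proved for Markov games~\cite{FGK}, for games of incomplete information~\cite{PR2}, and for sum-of-squares algorithms in normal-form games~\cite{AKS}.

Two recent papers are closest to ours. Chen et al.~\cite{CDFGP} prove hardness of such mixtures in explicitly given games with two or three players, and Anagnostides et al.~\cite{ADFGSZ} prove hardness of polynomial-support correlated equilibria in concave and polytope games. In both, $\eps$ tends to zero with the size of the instance. For constant $\eps$, Chen et al.\ show that in two-player games a mixture of constantly many product distributions can be found in polynomial time. Our result is for constant $\eps$ and for many players, the setting of~\cite{BBP}. To our knowledge it is the first hardness result in this setting that reaches above the bound (\ref{eq:bbp}).

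The reduction combines some known ideas. We encode a fixed-point problem as an imitation game~\cite{B}, and we damp the map as in~\cite{ADFGSZ}. As in~\cite{FGK,PR2,CDFGP}, we repeat the game so that the history gradually reveals which component of the mixture is being played. The obstacle at constant accuracy is that an action has only $\log m$ bits, so it can prepare for only about $\log m$ histories. This seems to limit the repetition to $\log\log m$ rounds. Our main point is that the history can be made informative to an outsider and yet nearly predictable to the players. Damping by a factor $\lambda$ forces the players to almost agree, in the spirit of~\cite{Aar}. Each round then reveals a constant amount of information, of which only $O(\lambda)$ is news to a typical player. This allows $(\log\log m)/\lambda$ rounds, and we are able to take $\lambda=O(\eps\log(1/\eps))$.

\section{Preliminaries}

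In an \emph{$n$-player $m$-action game} each player $i\in[n]$ has the action set $[m]$ and a payoff function $u_i:[m]^n\to[0,1]$. An algorithm is given either a circuit that computes $u_i(a)$ from $(i,a)$, or an oracle that answers such \emph{payoff queries}. We write $\Delta(B)$ for the set of distributions on $B$, and $\log$ for the binary logarithm.

\begin{definition}
A distribution $\mu\in\Delta([m]^n)$ is an \emph{$\eps$-correlated equilibrium} ($\eps$-CE) if $\E_{a\sim\mu}[u_i(\phi(a_i),a_{-i})-u_i(a)]\le\eps$ for every player $i$ and every switching rule $\phi:[m]\to[m]$.
\end{definition}

\begin{definition}
A distribution has \emph{rank} at most $T$ if it is given explicitly as a mixture $\sum_{t=1}^T\mu_t\prod_i x_i^t$ of product distributions, with arbitrary weights $\mu_t$.
\end{definition}

A distribution of support size $T$ has rank at most $T$. So does the average play of $T$ rounds of any dynamics in which the players randomize independently in each round.

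For $x\in\mathbb{R}^d$ let $\|x\|=(\frac1d\sum_i x_i^2)^{1/2}$. A \emph{$\delta$-fixed point} of $f$ is a point $x$ with $\|f(x)-x\|\le\delta$. We reduce from the following result, which builds on~\cite{HPV}.

\begin{theorem}[Rubinstein~\cite{R}]\label{thm:rub}
There are constants $L\ge1$ and $\delta\in(0,1)$ such that, for maps $f:[0,1]^d\to[0,1]^d$ that are $L$-Lipschitz in $\|\cdot\|$, finding a $\delta$-fixed point is PPAD-hard when $f$ is given by a circuit, and takes $2^{\Omega(d)}$ queries for a randomized algorithm when $f$ is given by an oracle.
\end{theorem}

Relative entropy $\KL$ and mutual information $I$ are measured in nats. We use their chain rules, Pinsker's inequality, and the inequality $\sum_y(\sqrt{p(y)}-\sqrt{q(y)})^2\le\KL(p\|q)$.

We also need a way to sample from a distribution $P$ with a shared seed, so that someone who knows the seed and an approximation $Q$ of $P$ can guess the outcome. The following lemma is a finite, continuous version of the rejection-sampling method of Harsha et al.~\cite{HJMR}. It is proved in Appendix~\ref{app:sample}.

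\begin{lemma}\label{lem:sample}
For every $\ell\ge1$ there is a set of $2^{3\ell4^\ell}$ \emph{seeds} and, for each seed $u$, there are maps $S_u,W_u$ from $\Delta(\{0,1\}^\ell)$ to itself such that the following hold for all $P,P',Q$. Expectations are over a uniform seed.
\begin{enumerate}
\item[(i)] $\E_u\,S_u(P)=P$.
\item[(ii)] $\|S_u(P)-S_u(P')\|_1\le2^{5\ell}\|P-P'\|_1$, and $S_u(P)$ can be computed with $2^{O(\ell)}$ arithmetic operations.
\item[(iii)] $W_u(Q)(b)\ge2^{-\ell-1}$ for all $b$, and
$\displaystyle \E_u\,\E_{b\sim S_u(P)}\log\frac1{W_u(Q)(b)}\le5\,\KL(P\|Q)+13$.
\end{enumerate}
\end{lemma}

\section{A Population Game}\label{sec:pop}

We first carry out the reduction in a game with a continuum of players, where no individual affects the aggregate. Section~\ref{sec:ce} passes to finitely many players.

\subsection{Construction}

Fix an $L$-Lipschitz map $f:[0,1]^d\to[0,1]^d$. Let $\gamma>0$ be a small constant that depends only on $L$ and $\delta$. Put
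\begin{gather*}
R=\lceil1/\eps\rceil,\qquad \lambda=\frac{\eps\ln R}{\gamma},\qquad D=\lfloor\gamma/\lambda\rfloor,\\
\ell=\left\lfloor\tfrac1{10}\log\log m\right\rfloor,\qquad r=D\ell,\qquad K=8^\ell,\qquad k=32^\ell .
\end{gather*}
We take $\eps$ small enough that $R\ge3$ and $\lambda\le\gamma$, and we take $m$ large in terms of $\eps$. The term $o(1)$ tends to zero as $m\to\infty$ with $\eps$ fixed, uniformly in everything else. There are $r$ \emph{rounds}, divided into $D$ \emph{phases} of length $\ell$. Round $j$ belongs to phase $e(j)=\lceil j/\ell\rceil$.

\paragraph{Types.} A \emph{type} is a pair $\theta=(c,u)$. Here $c\in[d]^r$ names one coordinate for each round, and $u=(u_{\kappa,e})_{\kappa\in[k],\,e\in[D]}$ is an array of seeds from Lemma~\ref{lem:sample}. We call the row $u_\kappa$ a \emph{thread}. The array has $3r2^{7\ell}\le\log m$ bits, so the set $\Theta$ of types has size at most $md^r$.

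\paragraph{Actions.} A \emph{forecast} is a distribution on the grid $\{0,\frac1R,\dots,1\}$ whose probabilities are all positive multiples of $R^{-3}$. A \emph{table for round $j$} lists at most $5K$ strings from $\{0,1\}^{j-1}$ and attaches a forecast to each. An \emph{action} consists of a table for round $j$ for each pair $(\kappa,j)\in[k]\times[r]$. An action has $2^{8\ell}\poly(\ell)\le2^{10\ell}\le\log m$ bits. By duplicating actions we may assume that there are exactly $m$.

A \emph{population profile} $\pi$ assigns a distribution $\pi_\theta\in\Delta([m])$ to each type. We write $\dist(\pi,\pi')=\max_\theta\|\pi_\theta-\pi'_\theta\|_1$.

\paragraph{Averages and signals.} A \emph{node} of round $j$ is a pair $v=(c_{<j},z)\in[d]^{j-1}\times\{0,1\}^{j-1}$. Given $\pi$, we define a vector $X_\pi(v)\in[0,1]^d$ for every node, by induction on the round. These vectors define the \emph{bit rule}: given $c$, a string $z$ of length $j-1$ is followed by the bit $1$ with probability
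\[
\tfrac14+\tfrac12X_\pi(c_{<j},z)_{c_j},
\]
and by $0$ otherwise.

Suppose that $X_\pi$ is defined for the rounds before $j$. The \emph{signal} of type $(c,u)$ in thread $\kappa$ and round $j$ is a random string $z\in\{0,1\}^{j-1}$, generated as follows. For $e=1,\dots,e(j)-1$, let $P_e$ be the law of the $\ell$ bits that follow $b_1\cdots b_{e-1}$ under the bit rule, and draw the block $b_e$ from $S_{u_{\kappa,e}}(P_e)$. Then append the remaining bits, of which there are fewer than $\ell$, directly by the bit rule. By Lemma~\ref{lem:sample}(i), if $u$ is uniform then the whole signal is distributed according to the bit rule.

Now draw a uniform type $\theta=(c,u)$, an action $a\sim\pi_\theta$, a uniform thread index $\kappa$, and the signal $z$ of round $j$. Let $\chi=1$ if table $(\kappa,j)$ of $a$ lists $z$, and in that case let $x$ be the mean of the attached forecast. Otherwise let $\chi=x=0$. Define
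\begin{equation}\label{eq:X}
X_\pi(c_{<j},z)_{c_j}=\frac{\sigma}{\max\{\alpha,\eps\}},\qquad\text{where }\ \alpha=\E[\chi\mid c_{\le j},z],\quad\sigma=\E[\chi x\mid c_{\le j},z].
\end{equation}
This completes the induction. Essentially, $X_\pi(v)$ is the average forecast of the players who reach $v$ and have listed it. The \emph{target} at $v$ is
\[
Y_\pi(v)=(1-\lambda)X_\pi(v)+\lambda f(X_\pi(v)).
\]

\paragraph{Payoffs.} The payoff $U_\theta(a,\pi)$ of type $\theta=(c,u)$ from action $a$ is the expected value of the following experiment. Draw $(\kappa,j)$ uniformly and draw the signal $z$. Round $Y_\pi(c_{<j},z)_{c_j}$ at random to an adjacent grid point $y$, preserving the expectation. If table $(\kappa,j)$ lists $z$ with forecast $q$, pay
\[
1+\frac{\ln q(y)}{6\ln R}\in[\tfrac12,1].
\]
Otherwise pay $0$.

\begin{lemma}\label{lem:lip}
We have $|U_\theta(a,\pi)-U_\theta(a,\pi')|\le\Gamma\dist(\pi,\pi')$ with $\Gamma=m\sqrt d$. Moreover, $X_\pi$ can be approximated to any inverse-polynomial accuracy in time $\poly(m,d^r)$ without evaluating $f$. The same holds for $U_\theta(a,\pi)$, using at most $2^r$ evaluations of $f$.
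\end{lemma}

\begin{proof}
Let $\eta_j$ be the largest difference between corresponding entries of $X_\pi$ and $X_{\pi'}$ in rounds up to $j$, with $\eta_0=0$. By Lemma~\ref{lem:sample}(ii), the two laws of a round-$j$ signal are within $2^{5\ell}r\eta_{j-1}$ in $\|\cdot\|_1$. Given $c_{\le j}$, each $z$ has probability at least $4^{-r}$. Hence (\ref{eq:X}) gives $\eta_j\le2^{O(r)}(\eta_{j-1}+\dist(\pi,\pi'))$, and so $\eta_r\le2^{O(r^2)}\dist(\pi,\pi')$. An entry of $Y_\pi$ changes by at most $(1+L\sqrt d)\eta_r$, and the expected payment is $R$-Lipschitz in that entry. Since $r=O(\log\log m)$, the Lipschitz constant is $2^{O(r^2)}\sqrt d\le\Gamma$.

There are at most $(2d)^r$ nodes, and (\ref{eq:X}) is a ratio of explicit sums over types, threads, and actions. The same recursion bounds the propagation of rounding errors. Finally, a given type reaches fewer than $2^r$ nodes.
\end{proof}

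\subsection{Equilibria}

A \emph{population equilibrium with $T$ states} consists of a distribution $(\mu_t)$ on $[T]$ and profiles $\pi^1,\dots,\pi^T$ such that, for every type $\theta$ and every switching rule $\phi$,
\begin{equation}\label{eq:popeq}
\sum_t\mu_t\,\E_{a\sim\pi^t_\theta}\left[U_\theta(\phi(a),\pi^t)-U_\theta(a,\pi^t)\right]\le2\eps .
\end{equation}
Fix such an equilibrium with $T\le e^{\gamma r}$, and write $X_t,Y_t$ for $X_{\pi^t},Y_{\pi^t}$. In this subsection $O(\cdot)$ hides absolute constants, independent of $\gamma$ and $\eps$.

We work in the following probability space. Draw a state $t\sim(\mu_t)$ and, independently, uniform $\theta=(c,u)$, $\kappa$, and $j$. Draw $a\sim\pi^t_\theta$. Draw all the blocks $b_1,\dots,b_D$ of thread $\kappa$ in state $t$, and complete $b_1\cdots b_{e(j)-1}$ to the signal $z$ using fresh randomness. Put
\[
v=(c_{<j},z),\qquad X=X_t(v)_{c_j},\qquad Y=Y_t(v)_{c_j},\qquad J=(\theta,a,\kappa,j,z).
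\]
Let $y$ be the rounding of $Y$. The indicator $\chi$, the forecast $q$, and its mean $x$ are as above; they are functions of $J$. By (\ref{eq:popeq}), no change of the tables that depends only on $(\theta,a)$ raises the expected payment by more than $2\eps$.

Two facts follow directly from (\ref{eq:X}):
\begin{equation}\label{eq:avg}
\bigl|\E[\chi(x-X)\mid t,j,c_{\le j},z]\bigr|\le\eps,\qquad\qquad \E[\chi X^2]\le\E[\chi x^2].
\end{equation}
Indeed, $\sigma-\alpha X$ vanishes if $\alpha\ge\eps$ and is at most $\alpha$ in absolute value otherwise. The second inequality is Jensen's, because $X\le\sigma/\alpha$ whenever $\alpha>0$.

The first lemma says that the players nearly agree, and that their forecasts have a bias much smaller than $\lambda$.

\begin{lemma}\label{lem:agree}
Let $\beta=\E\bigl[\chi\,|\E[Y\mid J]-x|\bigr]$. Then $\beta=O(\sqrt\gamma\,\lambda)$ and $\E[\chi(X-x)^2]=O(\lambda)$.
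\end{lemma}

\begin{proof}
Let $p$ be the law of $y$ given $J$. There is a forecast $q^*$ with $q^*\ge(1-\frac{R+1}{R^3})p$ pointwise: assign $\lfloor(R^3-R-1)p(y)\rfloor+1$ units of mass $R^{-3}$ to each $y$, and place the remaining units anywhere. Thus $\KL(p\|q^*)\le2(R+1)/R^3\le\eps$. Replacing every forecast by the corresponding $q^*$ gains at most $2\eps$, so
\[
\Lambda:=\E[\chi\,\KL(p\|q)]\le12\eps\ln R+\eps\le13\gamma\lambda .
\]

Let $h^2=\sum_y(\sqrt{p(y)}-\sqrt{q(y)})^2\le\KL(p\|q)$. Since $(\sqrt p+\sqrt q)^2\le8p+2(\sqrt p-\sqrt q)^2$, the Cauchy--Schwarz inequality gives
\[
|\E[Y\mid J]-x|=\Bigl|\sum_y(p(y)-q(y))(y-x)\Bigr|\le h\sqrt{8\,\E[(y-x)^2\mid J]+2h^2}.
\]
Put $V=\E[\chi(y-x)^2]$. A second application of Cauchy--Schwarz yields
\begin{equation}\label{eq:beta}
\beta^2\le\Lambda(8V+2\Lambda).
\end{equation}

Next, write $(y-x)^2=y^2-x^2-2x(y-x)$. Rounding adds at most $\eps^2$ to the second moment of $Y$, and $Y^2\le X^2+2\lambda$. Therefore, by (\ref{eq:avg}),
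\[
V\le\E[\chi(X^2-x^2)]+2\lambda+\eps^2+2\beta\le3\lambda+2\beta .
\]
Substituting in (\ref{eq:beta}) and using $\Lambda\le\lambda$ gives $\beta^2\le\Lambda(26\lambda+16\beta)$. Hence $\beta\le16\Lambda+\sqrt{26\Lambda\lambda}=O(\sqrt\gamma\,\lambda)$ and $V=O(\lambda)$. Finally, $\E[\chi(X-x)^2]\le2V+2\lambda^2$.
\end{proof}

Call the signal $z$ \emph{likely} if $\Pr(z\mid\theta,a,\kappa,j)\ge1/K$.

\begin{lemma}\label{lem:list}
$\Pr(z\text{ is likely and }\chi=0)\le8\eps$.
\end{lemma}

\begin{proof}
Fix $(\theta,a,\kappa,j)$. There are at most $K$ likely strings. Among the $5K$ slots of the table, at least $K$ are empty or hold a string of probability at most $1/(4K)$. Put each missing likely string in one of these slots, with any forecast. A string of probability $p\ge1/K$ earns at least $p/2$, and the entry that it replaces earned at most $p/4$. So this deviation gains at least a quarter of the probability in the statement, and the gain is at most $2\eps$.
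\end{proof}

The next lemma is the heart of the proof. Although there are up to $2^{D\ell}$ signals and a table holds only $5\cdot8^\ell$ of them, the signal is usually listed. We would like to apply Lemma~\ref{lem:sample}(iii) to the player's own prediction of each block. We cannot do so directly, because what the player is told about the state may depend on her seeds. We therefore replace her by an observer who knows only a sample from her belief. The sample is too short to be correlated with a typical thread.

\begin{lemma}\label{lem:cover}
$\Pr(\chi=0)=O(\gamma)+o(1)$.
\end{lemma}

\begin{proof}
Let $s=16^\ell$. Draw $\rho=(t_1,\dots,t_s)$ i.i.d.\ from the law of $t$ given $(\theta,a)$, independently of everything else given $(\theta,a)$. For a string $z$ of length $j-1$, let $w_t(z)$ be the probability that $z$ is the signal of type $\theta$ in thread $\kappa$ and round $j$, when the state is $t$. The observer's estimate of $X$ is
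\[
\hat X(z)=\frac{\sum_{i\le s}w_{t_i}(z)\,X_{t_i}(c_{<j},z)_{c_j}}{\sum_{i\le s}w_{t_i}(z)},
\]
or $0$ if the denominator vanishes. Note that $\hat X(z)$ depends only on $z$, $\rho$, $c$, and the seeds $u_{\kappa,e}$ with $e<e(j)$.

Recall that $P_e$ is the law of the $\ell$ bits that follow $b_1\cdots b_{e-1}$ under the bit rule. Let $Q_e$ be the same law with $\hat X$ in place of $X$. Define the costs and events
\[
C_e=\log\frac1{W_{u_{\kappa,e}}(Q_e)(b_e)}\in[0,\ell+1],\qquad \mathcal A_e=\{C_1+\dots+C_{e-1}\le\ell\}.
\]
The events $\mathcal A_e$ decrease with $e$.

\emph{Step 1: on $\mathcal A_{e(j)}$ the signal is usually listed.} Given $(\rho,\theta,\kappa)$, the quantity $2^{-C_1-\dots-C_{e-1}}$ is a probability distribution over the strings $b_1\cdots b_{e-1}$. So at most $2^\ell$ of these strings satisfy $\mathcal A_e$, and at most $4^\ell$ signals satisfy $\mathcal A_{e(j)}$. Given $(\theta,a,\kappa,j)$, the signal is independent of $\rho$. Hence the probability that $\mathcal A_{e(j)}$ holds and $z$ is not likely is at most $4^\ell/K$. By Lemma~\ref{lem:list},
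\begin{equation}\label{eq:step1}
\Pr(\mathcal A_{e(j)}\text{ and }\chi=0)\le8\eps+2^{-\ell}.
\end{equation}

\emph{Step 2: the observer predicts well.} Let $X^*=\E[X\mid J]$. By Lemma~\ref{lem:agree}, $\E[\chi(X-X^*)^2]\le\E[\chi(X-x)^2]=O(\lambda)$.

Fix $J$, and let $p=\Pr(z\mid\theta,a,\kappa,j)$. Then $\hat X(z)-X^*$ is the ratio of
\[
\frac1s\sum_iw_{t_i}(z)\bigl(X_{t_i}(v)_{c_j}-X^*\bigr)\qquad\text{to}\qquad\frac1s\sum_iw_{t_i}(z).
\]
The numerator has mean $0$, the denominator has mean $p$, and each has variance at most $p/s$. By Chebyshev's inequality, the denominator is below $p/2$ with probability at most $4/(sp)$. Thus $\E[(\hat X(z)-X^*)^2\mid J]\le8/(sp)$. Multiplying by $p$ and summing over the listed strings gives $\E[\chi(\hat X(z)-X^*)^2]\le40K/s=o(1)$. Together with (\ref{eq:step1}) and $\eps\le\lambda$, this yields
\[
\E\bigl[\one_{\mathcal A_{e(j)}}(X-\hat X(z))^2\bigr]=O(\lambda)+o(1).
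\]
The bit probabilities lie in $[\frac14,\frac34]$, so a single bit contributes at most $\frac43(X-\hat X)^2$ to relative entropy. Within a phase, the bits of the signal follow the bit rule. Hence the chain rule gives
\begin{equation}\label{eq:step2}
\sum_{e=1}^D\E\bigl[\one_{\mathcal A_e}\KL(P_e\|Q_e)\bigr]\le r\,(O(\lambda)+o(1)).
\end{equation}

\emph{Step 3: a typical thread is nearly independent of the observer.} Let $Z=(t,c,\rho)$. The threads $u_1,\dots,u_k$ are independent of each other and of $(t,c)$. Therefore
\[
\sum_{i=1}^kI(u_i;Z)\le I(u;Z)=I(u;\rho\mid t,c)\le s\ln T\le sr .
\]
By Pinsker's inequality, the law of $(Z,u_\kappa)$ is within total variation distance $\zeta=\sqrt{sr/k}=\sqrt{r2^{-\ell}}$ of the \emph{ideal} law, in which $Z$ has the same marginal and $u_\kappa$ is uniform and independent of $Z$. Under both laws, generate the blocks from $(t,c,u_\kappa)$ by the same rule.

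The objects $P_e$, $Q_e$, and $\mathcal A_e$ are determined by $Z$, the earlier seeds of the thread, and the earlier blocks. Under the ideal law $u_{\kappa,e}$ is independent of all these, so Lemma~\ref{lem:sample}(iii) gives
\[
\E\bigl[\one_{\mathcal A_e}\bigl(C_e-5\,\KL(P_e\|Q_e)\bigr)\bigr]\le13 .
\]
The integrand is $O(\ell)$ in absolute value. So under the true law the same expectation is at most $13+O(\ell\zeta)=13+o(1)$.

\emph{Step 4: conclusion.} If $\mathcal A_D$ fails then $\sum_e\one_{\mathcal A_e}C_e>\ell$. By Markov's inequality, Step 3, and (\ref{eq:step2}),
\[
\Pr(\mathcal A_D\text{ fails})\le\frac{r\,(O(\lambda)+o(1))+14D}{\ell}=O(\lambda D)+o(1)=O(\gamma)+o(1).
\]
Adding (\ref{eq:step1}) and using $\eps\le\gamma$ completes the proof.
\end{proof}

We can now extract a fixed point. For a node $v$, let $\bar X(v)=\E[X_t(v)\mid v]$.

\begin{theorem}\label{thm:pop}
If $\gamma$ is small enough in terms of $L$ and $\delta$, and $m$ is large enough in terms of $\eps$, then in every population equilibrium with $T\le e^{\gamma r}$ states there is a node $v$ for which $\bar X(v)$ is a $(\delta/2)$-fixed point of $f$.
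\end{theorem}

\begin{proof}
Let $B\in\{0,1\}^r$ be generated by the bit rule from $(t,c)$. Since $u$ is uniform and independent of $(t,c)$, the tuple $(t,c,j,z)$ has the same law as $(t,c,j,B_{<j})$. Given $j$, the coordinates $c_j,\dots,c_r$ are uniform and independent of $(t,v)$. By the chain rule and Pinsker's inequality,
\[
\gamma r\ge\ln T\ge I(t;B\mid c)=\sum_{i=1}^rI(t;B_i\mid c,B_{<i})\ge\frac r2\,\E\|X_t(v)-\bar X(v)\|^2 .
\]
Consider the displacements
\[
g=\bigl(f(X_t(v))-X_t(v)\bigr)_{c_j},\qquad \bar g=\bigl(f(\bar X(v))-\bar X(v)\bigr)_{c_j}.
\]
Both lie in $[-1,1]$. The last estimate and the Lipschitz property give $\E|g-\bar g|\le(L+1)\sqrt{2\gamma}$.

The variable $\bar g$ is a function of $(j,c_{\le j},z)$, and hence of $J$. Also $\lambda g=(Y-x)+(x-X)$. By Lemma~\ref{lem:agree} and (\ref{eq:avg}),
\[
\bigl|\E[\chi\bar gg]\bigr|\le\frac{\beta+\eps}{\lambda}=O(\sqrt\gamma).
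\]
Using Lemma~\ref{lem:cover}, we conclude that
\begin{align*}
\E\|f(\bar X(v))-\bar X(v)\|^2=\E[\bar g^2]&\le\E[\chi\bar gg]+\E|g-\bar g|+\Pr(\chi=0)\\
&=O(L\sqrt\gamma)+o(1).
\end{align*}
This is at most $\delta^2/4$ when $\gamma$ is small and $m$ is large.
\end{proof}

\section{Correlated Equilibrium}\label{sec:ce}

\subsection{Hardness}

\begin{theorem}\label{thm:main}
There are absolute constants $c,\eps_0>0$ such that the following holds for every fixed $\eps\le\eps_0$ and every $m\ge m_0(\eps)$. From an $L$-Lipschitz map $f:[0,1]^d\to[0,1]^d$ one can construct an $m$-action game with $n\le m^7d^{(\log\log m)/\eps}$ players such that:
\begin{enumerate}
\item[(a)] Each payoff can be computed with $\poly(n)$ time and $\poly(n)$ evaluations of $f$.
\item[(b)] The game has a pure $\eps$-Nash equilibrium, that is, an $\eps$-CE of support size one.
\item[(c)] From any $\eps$-CE of rank at most $(\log m)^{c/(\eps\log(1/\eps))}$ one can compute a $\delta$-fixed point of $f$, in polynomial time and with $\poly(n)$ evaluations of $f$.
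\end{enumerate}
\end{theorem}

\begin{proof}
Take $M=\lceil m(20\Gamma|\Theta|/\eps)^2\rceil$ players of each type, with $\Gamma$ as in Lemma~\ref{lem:lip}. Then $n=M|\Theta|\le m^7d^{4r}$, and $4r\le(\log\log m)/\eps$. For an action profile $a$, let $\pi(a)_\theta$ be the empirical distribution of the actions of the players of type $\theta$. The payoff $u_i(a)\in[0,1]$ of a player $i$ of type $\theta$ is the value $U_\theta(a_i,\pi(a))$, computed to within $\eps/10$ as in Lemma~\ref{lem:lip}. This gives (a).

For (b), the payoffs $U_\theta$ are continuous, so by Kakutani's theorem there is a profile $\pi^*$ in which each $\pi^*_\theta$ is supported on best replies to $\pi^*$. Round each $\pi^*_\theta$, within its support, to multiples of $1/M$. This yields an action profile $a$ with $\dist(\pi(a),\pi^*)\le m/M$. A unilateral deviation moves $\pi(a)$ by at most $2/M$, so it gains at most $2\Gamma(m+2)/M+\eps/5\le\eps$.

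For (c), note that $\gamma r\ge\gamma^3(\log\log m)/(40\,\eps\ln R)$. So for a suitable $c$ the rank $T$ of the given equilibrium $\sum_t\mu_t\prod_ix_i^t$ is at most $e^{\gamma r}$. Let $\pi^t_\theta$ be the average of $x^t_i$ over the players of type $\theta$. When $a$ is drawn from $\prod_ix_i^t$, the variances of the $m$ entries of $\pi(a)_\theta$ sum to at most $1/M$. Hence $\E\,\dist(\pi(a),\pi^t)\le|\Theta|\sqrt{m/M}$. It follows that for every player $i$ of type $\theta$ and every switching rule $\phi$, including the identity,
\[
\E\bigl|u_i(\phi(a_i),a_{-i})-U_\theta(\phi(a_i),\pi^t)\bigr|\le\frac\eps{10}+\Gamma\Bigl(|\Theta|\sqrt{m/M}+\frac2M\Bigr)\le\frac\eps5 .
\]
Averaging the $\eps$-CE inequalities over the players of type $\theta$ now gives (\ref{eq:popeq}). So Theorem~\ref{thm:pop} applies.

Each $\bar X(v)$ is an average of the vectors $X_t(v)$, with weights proportional to $\mu_t$ times the probability of $z$ under the bit rule of state $t$. That probability is at least $4^{-r}$. By Lemma~\ref{lem:lip} we can therefore compute every $\bar X(v)$ to within $\delta/(10L)$, evaluate $f$ at these points, and output one that is a $\delta$-fixed point.
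\end{proof}

\begin{corollary}\label{cor:main}
There is an absolute constant $c>0$ such that the following hold for every fixed $\eps\le\eps_0$. Write $p=c/(\eps\log(1/\eps))$.
\begin{enumerate}
\item[(i)] In $n$-player $n$-action games, a randomized algorithm that finds an $\eps$-CE of support size or rank at most $(\log n)^p$ must make $2^{n^{\Omega(\eps/\log\log n)}}$ payoff queries.
\item[(ii)] When such games are given by circuits, the same problem is PPAD-hard under reductions that run in time $N^{O(\log\log N)}$ on inputs of length $N$.
\item[(iii)] For every fixed $m\ge m_0(\eps)$, finding an $\eps$-CE of rank at most $(\log m)^p$ in $m$-action games given by circuits is PPAD-hard under polynomial-time reductions.
\end{enumerate}
All three statements hold for games that have a pure $\eps$-Nash equilibrium.
\end{corollary}

\begin{proof}
For fixed $m$ the game of Theorem~\ref{thm:main} has polynomial size, so (iii) follows from Theorem~\ref{thm:rub}.

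For (i) and (ii), given $n$, let $m=\lfloor n^{1/8}\rfloor$ and $d\le m^{\eps/\log\log m}$. The game of Theorem~\ref{thm:main} then has at most $m^8\le n$ players. Add dummy players and duplicate actions to obtain an $n$-player $n$-action game. An $\eps$-CE of the padded game projects to an $\eps$-CE of the original game, of no larger rank. Since $\log n\le(\log m)^2$ for large $n$, halving $c$ accounts for the change from $m$ to $n$.

Taking $d$ as large as allowed and applying the query bound of Theorem~\ref{thm:rub} gives (i). For (ii), an instance of length $N\ge d$ satisfies the condition on $d$ for some $n$ with $N\le n\le N^{O((\log\log N)/\eps)}$.
\end{proof}

Two consequences are worth recording. First, it is also hard to compute a samplable approximate CE in which each player uses at most $(\log n)^{p/4}$ actions, when $\eps$ is small enough. The sampling argument of~\cite{BBP} would turn a sufficiently accurate one into an $\eps$-CE of support size $O((\log n)^{p/4+1})$. This answers negatively the question raised in~\cite[Section 4.2]{BBP}. Second, under the hardness assumption of (ii), every polynomial-time learning dynamics needs more than $(\log n)^p$ rounds to reach an $\eps$-CE in some $n$-player $n$-action game. This is so even if the players know the game and coordinate their updates.

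\subsection{Computation}

The lower bound is nearly matched by known learning algorithms. The following statement about rank is due to~\cite{DDFG,PR}. The statement about support appears, for a constant number of players, in~\cite[Corollary 3.8]{DDFG}.

\begin{proposition}\label{prop:upper}
For every fixed $\eps$ there is a randomized algorithm that, using $\poly(n,m)$ time and payoff queries, finds with probability at least $2/3$ an $\eps$-CE of rank $(\log m/\eps)^{O(1/\eps)}$. The same holds for support size $(\log m/\eps)^{O(1/\eps)}\log n$.
\end{proposition}

\begin{proof}
The algorithms of~\cite{DDFG,PR} guarantee average swap regret at most $\eps$ after $T=(\log m/\eps)^{O(1/\eps)}$ rounds, against any sequence of reward vectors. Run one copy for each player, estimating the reward vectors to within $\eps$ by sampling. With high probability the average play is a $3\eps$-CE, and it is a uniform mixture of $T$ product distributions. Lemma~\ref{lem:sparse} in Appendix~\ref{app:sparse} converts it to an $O(\eps)$-CE of the stated support size. Finally, rescale $\eps$.
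\end{proof}

\section{Discussion}

For many players and fixed $\eps$, support size $O(\log^2n)$ always exists, whereas efficient algorithms are limited to $(\log n)^{\tilde\Theta(1/\eps)}$. The remaining factor of $\log(1/\eps)$ in the exponent enters only through the range of the logarithmic scoring rule in Lemma~\ref{lem:agree}.

\textbf{Open Question 1:} Is it hard to find an $\eps$-CE of support size $(\log n)^{c/\eps}$, and can hardness for growing $m$ be obtained by a polynomial-time reduction?

Our games have many players and are given succinctly. Some restriction on the number of players is necessary, because of the two-player algorithm of~\cite{CDFGP}. Our proof does not address explicitly given games with a constant number of players.

\textbf{Open Question 2:} Does the lower bound persist, under a subexponential hardness assumption for PPAD, in explicitly given three-player games?

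\appendix

\section{Proof of Lemma~\ref{lem:sample}}\label{app:sample}

A seed is a sequence of $4^\ell$ pairs $(y_h,s_h)\in\{0,1\}^\ell\times\{0,\dots,4^\ell-1\}$. To sample from $S_u(P)$, draw independent uniform numbers $\xi_h\in[0,1)$, and \emph{accept} index $h$ if $s_h+\xi_h<4^\ell P(y_h)$. Output $y_h$ for the first accepted $h$. If no index is accepted, output a fresh sample from $P$.

For a uniform seed, each index is accepted with probability $2^{-\ell}$, and given acceptance $y_h$ has law $P$. This proves (i). For (ii), run the procedure on $P$ and $P'$ with the same $\xi_h$. The two runs disagree on a given index with probability at most $4^\ell\max_y|P(y)-P'(y)|$. So the total variation distance grows by a factor of at most $16^\ell+1\le2^{5\ell}$. The acceptance probabilities are explicit, which gives the bound on the number of operations.

For an integer $i\ge0$, call $h$ \emph{$i$-eligible} if $s_h<2^i4^\ell Q(y_h)$. For a uniform seed this has probability at most $2^{i-\ell}+4^{-\ell}\le2^{i+1-\ell}$. To sample from $W_u(Q)$, output a uniform string with probability $1/2$. Otherwise choose $i\ge0$ with probability $2^{-i-1}$ and $\nu\ge1$ with probability $1/(\nu(\nu+1))$, and output $y_h$ for the $\nu$-th $i$-eligible index $h$, or an arbitrary string if there is none. Clearly $W_u(Q)(b)\ge2^{-\ell-1}$.

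For the second part of (iii) we may assume that $\KL(P\|Q)$ is finite. No index is accepted with probability at most $e^{-2^\ell}$, and this case contributes at most $(\ell+1)e^{-2^\ell}\le1$ to the expectation. To bound the rest, extend the seed to an infinite i.i.d.\ sequence. Let $b$ be the first accepted string, and let $i\ge0$ be the least integer with $P(b)\le2^iQ(b)$. The first accepted index is $i$-eligible; say it is the $\nu$-th such index. If it lies within the original seed, then
\[
\log\frac1{W_u(Q)(b)}\le i+2+2\log(\nu+1).
\]
The rejected trials that precede it are independent of $b$. For each fixed $i$, the expected number of $i$-eligible ones among them is at most $2^\ell\cdot2^{i+1-\ell}$. Hence $\E[\nu+1\mid b]\le2^{i+2}$, and by Jensen's inequality the right-hand side has conditional expectation at most $3i+6$.

Finally, $i\le1+\max\{0,\log(P(b)/Q(b))\}$. The negative part of $\log(P(b)/Q(b))$ has expectation at most $(\log e)/e<1$. So $\E\,i\le2+\KL(P\|Q)/\ln2$, and the total is at most $5\,\KL(P\|Q)+13$. \qed

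\section{From Rank to Support}\label{app:sparse}

We use the following concentration inequality~\cite[Lemma 1]{BBP2}. Suppose that each player $j$ independently draws $k$ samples from $x_j$, with empirical distribution $s_j$. Then for every player $i$ and action $b$,
\begin{equation}\label{eq:conc}
\Pr\bigl(|u_i(b,s_{-i})-u_i(b,x_{-i})|\ge\eps\bigr)\le\frac4\eps\,e^{-\eps^2k/2}.
\end{equation}

\begin{lemma}\label{lem:sparse}
Given an $\eps$-CE of the form $\frac1T\sum_t\prod_ix_i^t$, a randomized polynomial-time algorithm outputs, with probability at least $9/10$, an $O(\eps)$-CE of support size $O(T\eps^{-4}\log m\,\log(nmT/\eps))$.
\end{lemma}

\begin{proof}
Let $k=\lceil C\eps^{-2}\ln(nmT/\eps)\rceil$ for a large constant $C$, and let $N=2kT$. For each player $i$, independently, draw $N$ pairs $(t_h,a_h)$ with $t_h$ uniform and $a_h\sim x_i^{t_h}$. Let $N_t$ be the number of pairs with label $t$, and let $e_i^t$ be the empirical distribution of their actions, or the point mass at $a_1$ if $N_t=0$. Put
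\[
y_i^t=\E[e_i^t\mid a_1,\dots,a_N].
\]
Given the actions, the labels are independent with known laws $p_i(t\mid a_h)$. So $y_i^t$ can be computed by dynamic programming. With probability at least $19/20$, the following three statements hold for all $i$, $t$, and $b$.

First, $|u_i(b,y^t_{-i})-u_i(b,x^t_{-i})|\le2\eps$. Indeed, except with probability $ne^{-k/4}$ every player has $N_t\ge k$. In that case $e_j^t$ is the average, over $k$-subsets, of empirical distributions of $k$ i.i.d.\ samples from $x_j^t$. By multilinearity, $u_i(b,y^t_{-i})$ is thus a conditional expectation of a variable that satisfies (\ref{eq:conc}), up to this exceptional probability. The claim follows from Markov's inequality and a union bound.

Second, $y_i^t$ is within $O(\eps)$ in $\|\cdot\|_1$ of the measure that puts mass $\frac TNp_i(t\mid a_h)$ on each $a_h$. Indeed, the distance is at most $\E[\,|1-TN_t/N|\mid a_1,\dots,a_N]$. By Chernoff's bound $\sum_hp_i(t\mid a_h)=(1\pm\eps)N/T$, and then the conditional variance of $N_t$ is $O(k)$.

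Third, $\frac1N\sum_h\rho_i(a_h)\le2\eps$, where
\[
\rho_i(a)=\max_b\sum_tp_i(t\mid a)\bigl(u_i(b,x^t_{-i})-u_i(a,x^t_{-i})\bigr)\in[0,1].
\]
This is Hoeffding's inequality, since $\E\,\rho_i(a_h)\le\eps$ by the equilibrium condition.

Together these statements show that $\frac1T\sum_t\prod_iy_i^t$ is an $O(\eps)$-CE. In it each player uses at most $N$ actions, so only $nm^N$ switching rules matter. As in~\cite[Theorem 2]{BBP}, Hoeffding's inequality and a union bound show that $O((N\log m+\log n)/\eps^2)$ samples from it form an $O(\eps)$-CE with probability at least $19/20$.
\end{proof}

\end{document}
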